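\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=magenta]{hyperref}
\usepackage{xcolor}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\fX}{\mathfrak X}
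\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sW}{\mathsf W}
\newcommand{\Nb}{\overline{\nabla}}
\newcommand{\Db}{\overline{\Delta}}

\title{The Fargues--Scholze Correspondence at Generic Parameters\\ without Categorical Hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a quasi-split reductive group over a $p$-adic field and $\phi$ a generic semisimple L-parameter. For $\pi$ with parameter $\phi$, Castro computed the images of $i_{b!}\pi$, $i_{b\sharp}\pi$, $i_{b\sharp!}\pi$ and $i_{b!*}\pi$ under the Fargues--Scholze functor $c_\psi$. Besides a compatible classical correspondence, he assumed that $c_\psi$ is fully faithful, that it commutes with Eisenstein series, and that Hansen's conjecture at generous parameters holds. We prove the same formulas, and that $c_\psi$ is an equivalence at $\phi$, from standard properties of the classical correspondence alone. The result holds with no further hypothesis for $\mathrm{GL}_n$, unitary groups, $\mathrm{SO}_{2n+1}$ and $\mathrm{GSp}_4$. The four formulas also hold unconditionally for principal series of every quasi-split group. In an appendix we use numerical motives to show that Hecke operators are t-exact at supercuspidal parameters, for every reductive group.
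\end{abstract}

\tableofcontents

\section{Introduction}

Let $F/\mathbb Q_p$ be a finite extension, $G$ a quasi-split connected reductive group over $F$, and $k=\overline{\mathbb Q}_\ell$ with $\ell\ne p$. In the form given by Bertoloni Meli and Oi \cite{BMO}, the local Langlands correspondence matches two kinds of pairs. On one side are pairs $(b,\pi)$, with $b\in B(G)$ and $\pi$ an irreducible smooth representation of $G_b(F)$. On the other are pairs $(\phi,\rho)$, with $\phi$ an L-parameter and $\rho$ an irreducible representation of its centralizer $S_\phi$.

Fargues and Scholze \cite{FS} propose a categorical version. Their spectral action on the Whittaker representation $W_\psi$ defines a functor $a_\psi:\mathrm{QCoh}(\Par_G)\to D(\Bun_G)$. Its right adjoint $c_\psi$ should identify compact sheaves on $\Bun_G$ with coherent complexes on the stack $\Par_G$ of parameters. One would then like to know which complexes correspond to a given pair $(b,\pi)$.

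A semisimple parameter $\phi$ is \emph{generic} if no parameter with nonzero monodromy has semisimplification $\phi$. The parameters with semisimplification $\phi$ then form a closed substack $\nu_\phi:\cN/S_\phi\hookrightarrow\Par_G$, where $\cN$ is the nilpotent cone of $S_\phi$. If moreover $\cN$ is a point, $\phi$ is \emph{generous}. Following a proposal of Hansen \cite{Han}, Castro \cite{Cas} attached to each $\rho$ four complexes $\Nb_\rho$, $\Db_\rho$, $IC_\rho$, $\delta_\rho$ on $\cN/S_\phi$, and matched them with the four natural extensions of $\pi$ to $\Bun_G$. His theorem \cite[Theorem 3.3.2]{Cas} has four hypotheses, the first three imposed on $G$ and all of its Levi subgroups.
\begin{itemize}
\item[(H1)] There is a classical local Langlands correspondence, and its semisimplification is that of Fargues and Scholze.
\item[(H2)] Hansen's description of $c_\psi$ holds at all generous parameters \cite[Conjecture 3.1.3]{Cas}.
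\item[(H3)] $c_\psi$ intertwines geometric and spectral Eisenstein series.
\item[(H4)] $c_\psi$ is fully faithful on compact objects with parameter $\phi$.
\end{itemize}
Hypothesis (H2) is known for tori and, by Zou \cite{Zou}, for $\mathrm{GL}_n$. Hypothesis (H3) is work in progress of Hamann, Hansen and Mann. Granting it, (H4) holds for $\mathrm{GL}_n$ and many classical groups \cite{HM,HSX,BMK}. Tame parameters can also be approached through a differently constructed functor \cite{Zhu,GHILZ}. To our knowledge, the hypotheses of Castro's theorem have so far been established only for tori, and a proof of (H3) would add $\mathrm{GL}_n$.

We remove (H2), (H3) and (H4). Write (H1$^+$) for (H1) together with two standard properties of the classical correspondence, the Whittaker normalization and the endoscopic character identities. Precise statements are in Section \ref{sec:classical}.

\begin{thm}[Theorems \ref{thm:main} and \ref{thm:classical}]\label{thm:intro}
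Assume \textup{(H1$^+$)}, and let $\phi$ be a generic semisimple parameter. Then $c_\psi$ is an equivalence from finite sheaves on $\Bun_G$ with parameter $\phi$ to coherent complexes on $\Par_G$ supported on $\cN/S_\phi$. There is a bijection between $\Irr(S_\phi)$ and the pairs $(b,\pi)$ with Fargues--Scholze parameter $\phi$, under which
\begin{equation}\label{eq:four}
\begin{aligned}
c_\psi(i_{b!}\pi)&\cong\nu_{\phi*}\Nb_\rho, &\qquad c_\psi(i_{b\sharp}\pi)&\cong\nu_{\phi*}\Db_\rho,\\
c_\psi(i_{b\sharp!}\pi)&\cong\nu_{\phi*}IC_\rho, & c_\psi(i_{b!*}\pi)&\cong\nu_{\phi*}\delta_\rho.
\end{aligned}
\end{equation}
The equivalence matches the hadal t-structure with the perverse-coherent one, and the perverse t-structure with the standard one.

The same conclusions hold if one assumes only \textup{(H1)} and one instance of \textup{(H2)}, namely for $\phi$ viewed as a supercuspidal parameter of its minimal Levi subgroup.
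\end{thm}

The last assertion contains Castro's theorem. The first has only classical hypotheses, which are known for many groups. Theorem \ref{thm:main} itself needs less, and applies to some parameters of arbitrary groups.

\begin{cor}[Corollaries \ref{cor:groups}, \ref{cor:principal}, \ref{cor:BMO}]
Let $F$ be any $p$-adic field.
\begin{enumerate}
\item[i)] The conclusions of Theorem \ref{thm:intro} hold for $\mathrm{GL}_n$, $\mathrm U_n$, $\mathrm{SO}_{2n+1}$ and $\mathrm{GSp}_4$.
\item[ii)] For every quasi-split $G$, the formulas \eqref{eq:four} hold for all constituents $\pi$ of principal series with generic parameter.
\item[iii)] For $\mathrm{GL}_n$ the bijection is that of \cite{BMO} after dualizing $\rho$, as conjectured in \cite{Cas}.
\end{enumerate}
\end{cor}

Character identities determine Hecke operators only in the Grothendieck group. To recover cohomological degrees we prove the following. Special cases were known by global methods \cite{HanSC,ALB,BMHN}.

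\begin{thm}[Theorem \ref{thm:middle}]
Let $G$ be any connected reductive group over $F$, and let $\pi$ be an irreducible representation of $G_b(F)$ with supercuspidal Fargues--Scholze parameter. For every $V\in\Rep(\hat G)$, the complex $T_Vi_{b!}\pi$ is concentrated in degree zero.
\end{thm}

\begin{rem}
Two things are not proved here. The first is Theorem \ref{thm:intro} for every $G$ with no hypothesis at all, which would in particular construct a generic representation for every supercuspidal parameter. The second is the full comparison with \cite{BMO}. In general we show that the two bijections give the same $b$ and the same L-packet of $G_b$, but we do not compare the labels within a packet.
\end{rem}

We outline the proof. Let $M$ be the minimal Levi subgroup of $\phi$. A Hecke operator applied to an Eisenstein series from $M$ is filtered by Eisenstein series. This filtration goes back to \cite{BG}. On the Fargues--Fontaine curve it appears in \cite[IX.7]{FS} and, for the Borel, in \cite{Ham}; the general case is announced in \cite{HHS}. We prove the form we need, which concerns only the graded pieces.

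Classical intertwining operators show that certain thickenings of induced representations are free over a coinvariant algebra. The filtration shows that any cohomology of a Hecke operator in a wrong degree is killed by a product of distinct positive roots. Such a product is nonzero in the coinvariant algebra, so this cohomology vanishes. Full faithfulness then follows from a dimension count and from Kostant's description of the regular nilpotent orbit. The plan is modelled on Arkhipov and Bezrukavnikov's work on the affine flag variety \cite{AB}. In particular we take from them the reduction to minuscule and quasi-minuscule representations and the role of the regular orbit.

Section 2 collects background and constructs the filtration. Section 3 proves the main theorem under two conditions, one on $M$ and one on Levi subgroups of rank one over $M$. Section 4 verifies these conditions and draws consequences. The appendix is independent of Section 3.

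\subsection{Notation}
\begin{itemize}
\item We fix an isomorphism $k\cong\mathbb C$. The residue field of $F$ has $q$ elements, and $W_F$ is the Weil group. Normalized parabolic induction is written $i_P^G$. The split centre of a Levi subgroup $L$ is $A_L$, and $\fa_L=X_*(A_L)_{\mathbb R}$.
\item As in \cite{HHS}, we use the six functors obtained from \cite{Sch} by $\ell$-adic realization. The functors $i_{b!},i_{b\sharp},i_{b*},i_b^*,i_b^!$ are always the renormalized ones of \cite[\S1.1]{Han}, and $i_b^*A$ is the \emph{stalk} of $A$. The hadal and perverse t-structures are those of \cite[\S1.2]{Han}, with intermediate extensions $i_{b\sharp!}$ and $i_{b!*}$. We identify a representation of $G(F)$ with its image under $i_{1!}$.
\item $\Pi_\phi(G)$ is the set of pairs $(b,\pi)$ with Fargues--Scholze parameter $\phi$.
\item The \emph{slope} of $b$ is $-\nu_b$. Hecke operators are normalized as in \cite{Cas}: $T_V$ subtracts the central character of $V$ from the Kottwitz invariant. With the opposite normalization one changes the signs of $C(P)$ and $\xi_P$ below, and among our final results only Corollary \ref{cor:BMO} is affected.
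\item We fix a Euclidean norm on absolute cocharacters which is invariant under the Weyl and Galois groups, and put $|b|=|\nu_b|$. A proper generization of $b$ has strictly smaller norm. So $\{|b|<s\}$ and $\{|b|\le s\}$ are open in $\Bun_G$.
\end{itemize}

\section{Technical foundations}

\subsection{Generic L-parameters}\label{sec:param}

Fix a generic semisimple parameter $\phi$. Choose a Levi subgroup $M$ which is minimal such that, after conjugation, $\phi$ factors through ${}^LM$. Then $\phi$ is a supercuspidal parameter of $M$. It is also a generic parameter of every Levi subgroup $L\supset M$, and we write $S_L$ for its centralizer in $\hat L$. Everything we define for $G$ is also defined for $L$, and then carries an index $L$.

Put $S=S_G$ and $T=S_M^\circ=(Z(\hat M)^{W_F})^\circ$, with Lie algebras $\fs$ and $\ft$. The group $S^\circ$ is reductive with maximal torus $T$, and $S_M=Z_S(T)=T\cdot Z_S(S^\circ)$ \cite[\S\S2.6, 3.2]{Cas}. The group $\sW=N_S(T)/S_M$ is the stabilizer of the class of $\phi$ in $N_G(M)(F)/M(F)$. Let $\sW^\circ$ be the Weyl group of $S^\circ$, and put
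\[\Omega=\sW/\sW^\circ=S/S^\circ S_M .\]

\emph{Root} will always mean root of $(S^\circ,T)$. We view a root $\beta$ as a character of $S_M$, and write $h_\beta\in\ft^*$ for its differential. The torus $T$ acts on each $\tau\in\Irr(S_M)$ by a character $\lambda_\tau$. There is an irreducible representation $\tilde\tau$ of $S^\circ S_M$ with extremal weight $\lambda_\tau$ whose $\lambda_\tau$-weight space is $\tau$. If $\lambda_\tau$ is orthogonal to all coroots, then $\tilde\tau$ extends $\tau$.

We identify $X^*(T)_{\mathbb R}$ with $\fa_M$. Each parabolic $P=MU$ defines a closed dominant chamber $C(P)\subset\fa_M$, hence a system of positive roots. It also defines a cocharacter $\xi_P=\det\mathrm{Lie}(U)$ of $T$. The walls of the chambers are the $\fa_L$ with $L$ \emph{of rank one over $M$}, meaning that $M$ is a maximal Levi subgroup of $L$. For such $L$, either $S_L^\circ=T$ and $[S_L:S_M]\le2$, or $S_L^\circ$ has one pair of roots $\pm\beta$. In the second case $\fa_L=\ker\beta^\vee$ and $S_L=S_L^\circ S_M$. Every root arises in this way.

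Let $R_M$ be the completed local ring of $\ft$ at $0$, and put
\[R^\circ=R_M^{\sW^\circ},\qquad R=R_M^{\sW},\qquad \Lambda_G=R_M\otimes_{R^\circ}k .\]
The product of the $h_\beta$ over all positive roots is nonzero in the coinvariant algebra $\Lambda_G$, since it spans the socle. Let $\fm$ be the maximal ideal of $\phi$ in the ring of functions on $\Par_G$.

\begin{lem}\label{lem:model}
The completed local ring of the coarse moduli space at $\phi$ is $R$. The base change of $\Par_G$ to $R$ is
\[\fX=\mathrm{Spec}\bigl(\cO(\fs)\otimes_{\cO(\fs)^S}R\bigr)/S,\]
and the map $\fX_M\to\fX$ is induced by $\ft\subset\fs$.
\end{lem}

\begin{proof}
Let $d:W_F\to\mathbb Z$ be the degree map, and send $s\in S^\circ$ to the parameter $w\mapsto s^{d(w)}\phi(w)$. Genericity gives $H^2(W_F,\hat{\mathfrak g})=0$. So the scheme of parameters is smooth at $\phi$, and $\dim H^1(W_F,\hat{\mathfrak g})=\dim\fs$. The derivative $\fs\to H^1(W_F,\hat{\mathfrak g})$ is injective, because $\fs$ is a direct summand of $\hat{\mathfrak g}$ with trivial action.

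Hence $\hat G\times^SS^\circ$ maps to the scheme of parameters by a map which is \'etale at $(1,1)$ and an isomorphism on its closed orbit. By Luna's fundamental lemma it is locally the base change of an \'etale map of quotients. Finally, the exponential identifies the completions of $\fs/S$ and $S^\circ/S$ along the nilpotent and unipotent cones.
\end{proof}

We write $\cO$ for $\cO_\fX$ and omit $\nu_{\phi*}$ from now on.

\subsection{Sheaves on the nilpotent cone}

Let $\cD$ be the category of bounded coherent complexes on $\Par_G$ supported on $\cN/S$. It is a full subcategory of $\Perf(\fX)$. A \emph{type} of an object of $\cD$ is an irreducible $S$-representation occurring in its cohomology. For $\rho\in\Irr(S)$, let $|\rho|$ be the norm of its extremal weights. Let $\cD_{\le s}$ be the thick subcategory generated by the $\rho\otimes\cO_\cN$ with $|\rho|\le s$, and define $\cD_{<s}$ similarly.

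Let $\mu:\tilde\cN=S^\circ\times^B\mathfrak u\to\cN$ be the Springer resolution, where $B$ has the negative roots. For dominant $\lambda$ put $\Nb_\lambda=\mu_*\cO(\lambda)$ and $\Db_\lambda=\mu_*\cO(w_0\lambda)$. Each $\rho\in\Irr(S)$ is induced from a representation $E\otimes L(\lambda)$ of the stabilizer of an irreducible $S^\circ$-module $L(\lambda)$. The objects $\Nb_\rho$ and $\Db_\rho$ are induced in the same way from $E\otimes\Nb_\lambda$ and $E\otimes\Db_\lambda$ \cite[\S2.6]{Cas}.

We shift the perverse-coherent t-structure so that these objects lie in its heart. Its two halves are generated by the $\Db_\rho[n]$ with $n\ge0$ and by the $\Nb_\rho[n]$ with $n\le0$ \cite{Bez}, \cite[\S2.6]{Cas}. The object $IC_\rho$ is the image of the natural map $\Db_\rho\to\Nb_\rho$, and $\delta_\rho$ is $\rho$ placed at the origin.

\begin{lem}\label{lem:cone}
Let $\rho\in\Irr(S)$ and $s=|\rho|$.
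\begin{enumerate}
\item[i)] $\Nb_\rho$ is a sheaf. It surjects onto $\delta_\rho$, and all types of the kernel have norm $>s$. If the weights of $\rho$ are orthogonal to all coroots, then $\Nb_\rho=\rho\otimes\cO_\cN$.
\item[ii)] Every sheaf in $\cD$ is obtained by extensions and direct summands from the objects $V\otimes\cO_\cN[n]$ with $V\in\Rep(S)$ and $n\ge0$.
\item[iii)] $\cD_{\le s}$ is the thick subcategory generated by the $\Nb_{\rho'}$ with $|\rho'|\le s$.
\item[iv)] The cone of $\Db_\rho\to\Nb_\rho$ lies in $\cD_{<s}$, and $\RHom(\Db_\rho,\cD_{<s})=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By the definitions, and since every object is a summand of the induction of its restriction to $S^\circ$, we may assume that $S$ is connected.

For i), $\Nb_\lambda$ is a graded sheaf with lowest piece $L(\lambda)$, in which $L(\lambda')$ has multiplicity $\dim L(\lambda')_\lambda$ \cite{Bro}. Also $\mu_*\cO=\cO_\cN$.

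For ii), we may assume that the sheaf $\cF$ is an $\cO_\cN$-module. It is then a summand of $\cF\otimes^L_\cO\cO_\cN$. Now use a finite resolution of $\cF$ by summands of bundles $V\otimes\cO$.

By \cite[\S3]{Bez}, $\mu_*\cO(w\lambda)$ agrees with $\Nb_\lambda$ modulo the $\Nb_{\lambda'}$ with $\lambda'<\lambda$. Since $L(\lambda)\otimes\cO_\cN$ is filtered by the $\mu_*\cO(\nu)$ for the weights $\nu$ of $L(\lambda)$, this gives one inclusion in iii). For the other, use the Koszul resolution of $\tilde\cN\subset\fs\times S/B$. It builds $\Nb_\lambda$ from the bundles $H^i(S/B,\cO(\lambda-\Sigma))\otimes\cO$, with $\Sigma$ a sum of distinct positive roots. By Bott's theorem their highest weights are $\le\lambda$. So $\Nb_\lambda\otimes^L\cO_\cN$ and its summand $\Nb_\lambda$ lie in $\cD_{\le s}$.

The same result of \cite{Bez} gives the first half of iv). The second half holds on $\cN/S$ by \cite[\S3]{Bez}. It then holds on $\fX$, because $\cN$ is cut out by a regular sequence of invariant functions, so that the derived restriction of $\Db_\lambda$ to $\cN$ is filtered by shifts of $\Db_\lambda$.
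\end{proof}

\subsection{Review of Fargues--Scholze theory}\label{sec:FS}

Fargues--Scholze parameters are compatible with isomorphisms, twists, central characters, parabolic induction and the functors $i_{b!}$ \cite[IX.0.5, IX.7]{FS}.

A sheaf on $\Bun_G$ is \emph{finite} if its stalks are bounded with cohomology of finite length and almost all vanish. Its \emph{constituents} are the pairs $(b,\pi)$ with $\pi$ an irreducible subquotient of $H^*(i_b^*A)$. Finiteness is preserved by Hecke operators \cite[IX.2.2]{FS}, and by $i_{b\sharp}$, $i_b^!$ and the Eisenstein functors $\Eis_Q=\Eis_{Q!}$ \cite[Theorems 1.2.1, 1.3.1]{HHS}.

Let $\Gamma_\fm$ denote local cohomology at $\fm$, and let $D(\Bun_G)_\phi$ consist of the $A$ with $\Gamma_\fm A=A$. A finite sheaf lies in it exactly when its constituents lie in $\Pi_\phi(G)$, and is then killed by a power of $\fm$. Complexes supported at $\fm$ on $\Par_G$ and on $\fX$ are the same, so the spectral action gives an action $*$ of $\Perf(\fX)$ on $D(\Bun_G)_\phi$. For $V\in\Rep(S)$ we write $V*A$ for $(V\otimes\cO)*A$. This is $T_VA$ when $V$ comes from $\hat G$, and a summand of such an object in general. The functors $V*$ and $V^\vee*$ are adjoint on both sides.

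Eisenstein functors are transitive. If $A$ is supported at $b_L\in B(L)$, then $\Eis_QA$ is supported on generizations of the image of $b_L$ in $B(G)$, because every $Q$-bundle specializes to a split one. We also use \cite[Proposition 2.2.12, Corollary 2.2.14]{HHS}. Let $b_M\in B(M)$ be basic, with slope $\lambda$ and image $b\in B(G)$. Then
\begin{equation}\label{eq:eis}
\Eis_P\,i_{b_M!}\Pi\cong
\begin{cases}
i_{b!}\,i_{P_b}^{G_b}\Pi&\text{if }\lambda\in C(P),\\
i_{b\sharp}\,i_{P_b}^{G_b}\Pi&\text{if }-\lambda\in C(P).
\end{cases}
\end{equation}
Here $P_b$ is the parabolic of $G_b$ with Levi $M_{b_M}$ determined by $P$. In each of the two cases, every such parabolic occurs for some $P$.

\subsection{Review of induced representations}\label{sec:ind}

The representation $W_\psi$ is projective \cite[Appendix]{CS}. Its Bernstein components are finitely generated, and its Jacquet modules are Whittaker representations of Levi subgroups \cite{BH}. We equip Levi subgroups with these. For an irreducible representation $\sigma$ of a Levi subgroup, $\Hom(W_\psi,i_P^G\sigma)$ has dimension at most one, and the dimension does not depend on $P$. We call $\sigma$ \emph{$\psi$-generic} if it is one.

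We recall the results of Harish-Chandra and Silberger on the Plancherel function $\mu$ and the intertwining operator $J_{\overline P|P}$; see \cite[\S5.4]{Sil} and \cite[\S1]{Hei}.

\begin{thm}\label{thm:HC}
Let $M$ be a maximal Levi subgroup of a reductive group $L$, and $\sigma$ an irreducible supercuspidal representation of $M(F)$. Call $\sigma$ self-conjugate if a nontrivial element of $N_L(M)(F)/M(F)$ fixes it.
\begin{enumerate}
\item[i)] Let $\sigma$ be self-conjugate. If $\mu(\sigma)=0$, then $i_P^L\sigma$ is irreducible. Otherwise it is a direct sum of two irreducible representations, and $J_{\overline P|P}$ is regular and bijective at $\sigma$.
\item[ii)] $\mu$ has a pole at $\sigma$ if and only if $i_P^L\sigma$ has an essentially square-integrable constituent. If $\sigma$ is not self-conjugate, this is equivalent to the reducibility of $i_P^L\sigma$.
\item[iii)] Every zero $\sigma_0$ of $\mu$ is self-conjugate, and $\sigma_0\otimes\delta_P^t$ is a pole for some real $t\ne0$. Every pole has this form.
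\end{enumerate}
\end{thm}

\begin{lem}\label{lem:devissage}
Fix a cuspidal support $(M,\sigma)$ of a reductive group. Let $\Phi$ be an exact functor from finite complexes with this cuspidal support to bounded complexes of representations. Suppose that $\Phi(i_P\sigma)$ lies in degree zero for every $P$ with Levi $M$. Then for every irreducible $\pi$ with this cuspidal support, $\Phi(\pi)$ lies in degree zero and is a quotient of some $\Phi(i_P\sigma)$.
\end{lem}

\begin{proof}
There are finitely many $\pi$. Each is a quotient of one $i_P\sigma$ and a subrepresentation of another. Suppose that $n>0$ is maximal such that $H^n\Phi(\pi)\neq0$ for some $\pi$. An exact sequence $0\to K\to i_P\sigma\to\pi\to0$ gives $H^n\Phi(\pi)\cong H^{n+1}\Phi(K)=0$, a contradiction. Negative degrees are excluded dually. So $\Phi$ is t-exact, which gives the last claim.
\end{proof}

\subsection{Hecke operators on Eisenstein series}

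Let $P=MU$ be a parabolic. For $V\in\Rep(S)$, let $V_n\in\Rep(S_M)$ be the subspace of $\xi_P$-weight $n$. A map $f:V\otimes\cO\to V'\otimes\cO$ restricts on $\fX_M$ to maps $f_n$ between the bundles attached to $V_n$ and $V'_n$.

\begin{prop}\label{prop:filtration}
Let $A\in D(\Bun_M)_\phi$ be either finite or a shift of a representation of $M(F)$. Then $\Eis_PA\in D(\Bun_G)_\phi$. For each $V\in\Rep(S)$, the object $V*\Eis_PA$ has a finite increasing filtration with
\[\gr_n(V*\Eis_PA)\cong\Eis_P(V_n*A).\]
For $f$ as above and $g\in\mathrm{End}(A)$, the map $f*\Eis_P(g)$ lifts to a filtered map which induces $\Eis_P(f_n*g)$ on $\gr_n$.
\end{prop}

\begin{proof}
\emph{Step 1: Hecke operators.} Let $V$ be a representation of $({}^LG)^I$. By base change, $T_V\Eis_PA$ is a $!$-pushforward to $\Bun_G\times(\mathrm{Div}^1)^I$. It comes from the stack $Y$ which classifies a $P$-bundle $\mathcal E_1$ and a modification $\mathcal E_2$ of the induced $G$-bundle. Write $\deg$ for the degree of the vector bundle attached to a $P$-bundle and $\mathrm{Lie}(U)$. By \cite[VI.3.1]{FS}, the Hecke stack of $P$ maps bijectively to $Y$ and stratifies it according to $\deg\mathcal E_2-\deg\mathcal E_1$. The locus where this integer is at most $n$ is open, as the degree of a reduction can only rise under specialization. Excision gives a finite increasing filtration.

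To compute $\gr_n$, push forward first to the stack which remembers the $P$-bundle $\mathcal E_2$ and the modification of $M$-bundles. Locally over $\Bun_P$ this map is $\mathrm{Gr}_P\to\mathrm{Gr}_M$. So the Satake sheaf of $V$ is replaced by its constant term. That is the Satake sheaf of $V_n$, shifted by $[-n]$ and twisted by an unramified character \cite[VI.7.13, VI.9.6, IX.7.1]{FS}. The shift accounts for the change of dimension in $\mathrm{IC}_{\Bun_P}$. The two pullbacks of the modulus character in $\mathrm{IC}_{\Bun_P}$ differ by a second unramified character. By base change, $\gr_n\cong\Eis_P(T_{V_n}A)$, with each leg twisted by $w\mapsto\xi_P(\sqrt q)^{c\,d(w)}$ for a constant $c$.

The normalizations give $c=0$. This is also forced by \cite[IX.7.3]{FS}: otherwise Step 2 would show that normalized induction twists all parameters by this cocycle.

The construction is functorial in $V$ and $A$, and compatible with restriction to diagonals of $(\mathrm{Div}^1)^I$. At the base point, it follows that maps of $\hat G$-representations, elements of $W_F^I$ and endomorphisms of $A$ act by filtered maps. On the graded pieces they induce the corresponding operators for $M$.

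\emph{Step 2: maps of vector bundles.} Let $Z/\hat G$ be a finite union of components of $\Par_G$ containing $\phi$ and the support of $\Eis_PA$. It exists by compactness in the first case, and by \cite[IX.7.3]{FS} in the second. Evaluation at suitable $\gamma_1,\dots,\gamma_m\in W_F$ embeds $Z$ as a closed subscheme of $\hat G^m$. Let $V,V'\in\Rep({}^LG)$. By linear reductivity, a map between the associated bundles on $Z/\hat G$ extends to $\hat G^m/\hat G$. By the Peter--Weyl theorem it is therefore a sum of composites
\[V\longrightarrow V'\otimes U^\vee\otimes U\xrightarrow{\,1\otimes1\otimes(\gamma_i)\,}V'\otimes U^\vee\otimes U\longrightarrow V',\]
where $U\in\Rep(({}^LG)^m)$ and the outer maps are $\hat G$-equivariant. The spectral action takes such a composite to the corresponding composite of operators from Step 1 \cite[X.1.3]{FS}. This proves the last assertion for these maps.

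Taking $V=V'=1$, we see that functions on $Z/\hat G$ act on $\Eis_PA$ through their action on $A$. So $\Eis_PA\in D(\Bun_G)_\phi$. The ring $R$ also acts through $A$: either a power of $\fm$ acts by zero, or $\Eis_PA$ is a shift of an $\fm$-power torsion representation. Maps of these bundles over $\fX$ are $R$-linear combinations of maps over $Z/\hat G$, so the assertion holds for them too.

\emph{Step 3: summands.} Any $V\in\Rep(S)$ is the image of an idempotent $e$ on the restriction of a representation of ${}^LG$. Let $\tilde e$ be the filtered lift from Step 2. Then $\tilde e^2-\tilde e$ vanishes on all graded pieces, hence is nilpotent. So a polynomial in $\tilde e$ is an idempotent with the same underlying map and the same graded pieces. Its image is the required filtered object. Filtered lifts of maps are obtained by composing with inclusions and projections.
\end{proof}

\section{Main Theorem}

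\subsection{Statement}\label{sec:statement}

Throughout this section we assume the following two conditions.
\begin{itemize}
\item[(A)] There is exactly one $\psi$-generic irreducible representation $\sigma$ of $M(F)$ with parameter $\phi$. For each $\tau\in\Irr(S_M)$ we have $\tau*\sigma\cong i_{b_\tau!}\sigma_\tau$ on $\Bun_M$ with $\sigma_\tau$ irreducible, and $\tau\mapsto(b_\tau,\sigma_\tau)$ is a bijection onto $\Pi_\phi(M)$.
\item[(B)] For each $L$ of rank one over $M$, the representation $i_P^L\sigma$ is reducible if and only if $\Omega_L\ne1$.
\end{itemize}
Both pass to every Levi subgroup between $M$ and $G$, so our results apply to those groups as well. The element $b_\tau$ is basic with slope $\lambda_\tau$, and $\sigma_\tau$ is supercuspidal. By the uniqueness of $\sigma$, its stabilizer in $N_G(M)(F)/M(F)$ is $\sW$.

After conjugation, any pair in $\Pi_\phi(G)$ has cuspidal support $(L_{b_L},\sigma')$, where $L\supset M$, the element $b_L$ is basic, and $(b_L,\sigma')\in\Pi_\phi(L)$. Let $\Pi_\phi^{\Eis}$ be the set of pairs for which $L=M$. These are the pairs with cuspidal support $\sigma_\tau$ for some $\tau$. Let $\cC$ be the category of finite sheaves with all constituents in $\Pi^{\Eis}_\phi$.

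\begin{thm}\label{thm:main}
Assume \textup{(A)} and \textup{(B)}.
\begin{enumerate}
\item[i)] $\cC$ is a direct factor of the category of finite sheaves, and $c_\psi:\cC\to\cD$ is an equivalence.
\item[ii)] There is a bijection $\rho\mapsto(b_\rho,\pi_\rho)$ from $\Irr(S)$ to $\Pi_\phi^{\Eis}$ under which the four formulas \eqref{eq:four} hold. If $\pi_\rho$ has cuspidal support $\sigma_\tau$, then $\tau$ occurs in an extremal weight space of $\rho$. Moreover $i_P^G\sigma\cong\bigoplus_{\rho\in\Irr(\Omega)}\pi_\rho^{\oplus\dim\rho}$.
\item[iii)] The hadal and perverse t-structures restrict to $\cC$. Under $c_\psi$ they become the perverse-coherent and standard t-structures.
\end{enumerate}
\end{thm}

\begin{rem}
Condition (A) is the content of the theorem for $G=M$, and (B) is a consequence of the last formula in ii) for the groups of rank one over $M$. So the hypotheses are instances of the conclusion for these Levi subgroups.
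\end{rem}

The torus $T$ is isogenous to the torus of unramified characters of $M(F)$. So the completed universal unramified twist $\hat\sigma$ of $\sigma$ is a representation on a free $R_M$-module, and the spectral action of $R_M$ is its module structure. For an $R_M$-module $\Lambda$ of finite length and $\tau\in\Rep(S_M)$, put
\[E_P(\tau,\Lambda)=\Eis_P\bigl(\tau*(\hat\sigma\otimes_{R_M}\Lambda)\bigr),\qquad E_P(\tau)=E_P(\tau,k).\]
By Proposition \ref{prop:filtration}, $V*E_P(\tau,\Lambda)$ is filtered with graded pieces $E_P(V_n\otimes\tau,\Lambda)$.

Let $\cC^0\subset\cC$ consist of the objects whose stalks lie in degree zero. By \eqref{eq:eis}, $E_P(\tau,\Lambda)\in\cC^0$ if $\tau$ is irreducible and $\lambda_\tau\in C(P)$.

Let $\hat W$ be the completion of $W_\psi$ at the point $(M,\sigma)$ of the Bernstein variety. Then $\cW=\Gamma_\fm\hat W$ is a direct summand of $\Gamma_\fm W_\psi$. Define
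\[a:\Perf(\fX)\to D(\Bun_G)_\phi,\qquad a(\cF)=\cF*\cW .\]
Objects of $\cC$ are killed by a power of $\fm$, and $\sigma_\tau$ is $\psi$-generic only for $\tau=1$. Hence
\begin{equation}\label{eq:whit}
\RHom(\cW,A)=\RHom(W_\psi,i_1^*A)\qquad(A\in\cC).
\end{equation}

\subsection{The trivial stratum}

Let $\pi_0$ be the $\psi$-generic constituent of $i_P^G\sigma$. It is unique and has multiplicity one. The proof below uses Shahidi's device of normalizing intertwining operators by Whittaker data.

\begin{prop}\label{prop:trivial}
Let $P$ be any parabolic with Levi $M$.
\begin{enumerate}
\item[i)] There is a $\Lambda_G$-linear isomorphism $E_P(1,\Lambda_G)\cong E_P(1)\otimes_k\Lambda_G$.
\item[ii)] We have $a(\cO_\cN)\cong\pi_0$ and $E_P(1)\cong k[\Omega]*\pi_0$. The map $\cW=a(\cO)\to a(\cO_\cN)$ is nonzero.
\end{enumerate}
\end{prop}

\begin{proof}
The completion of the Bernstein centre at $(M,\sigma)$ is $R_M^{\sW}=R$. Let $\mathcal B$ be the category of finitely generated objects in the corresponding completion of the Bernstein block. Their spaces of invariants under compact open subgroups are finite $R$-modules. They are therefore derived $\fm$-complete, so $\Gamma_\fm$ is fully faithful on $\mathcal B$. The object $\hat I_P=i_P^G\hat\sigma$ is projective in $\mathcal B$, and $\hat W$ is the projective cover of $\pi_0$.

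\emph{Step 1: all the $\hat I_P$ are isomorphic over $R_M$.} By induction in stages, it suffices to compare $P$ with $\overline P$ when $G$ has rank one over $M$. If $i_P^G\sigma$ is reducible, then $\sigma$ is self-conjugate by (B), so $J_{\overline P|P}$ is regular and bijective at $\sigma$. Suppose that it is irreducible. The operator $J_{\overline P|P}$ is invariant under unramified twists of $G$, so it depends on one variable. After multiplication by a power of that variable it is regular and nonzero at $\sigma$, hence bijective there. In both cases Nakayama's lemma applies.

In particular $\pi_0$ is both a subrepresentation and a quotient of $i_P^G\sigma$. Write $\hat I=\hat I_P$.

\emph{Step 2: descent.} The $R_M$-module $\Hom(\hat W,\hat I)$ is free of rank one. Fix a generator $v$. By generic irreducibility, the $R_M$-linear endomorphisms of $\hat I$ are scalars. By Step 1, each $w\in\sW$ therefore gives a unique $w$-semilinear automorphism $A_w$ of $\hat I$ with $A_wv=v$. These form an action of $\sW$.

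Let $s$ be the reflection in a root, and $L$ the associated Levi subgroup. By Step 1 we may compute $A_s$ with a parabolic $P$ such that $PL$ is parabolic. By uniqueness, $A_s$ is then induced from the corresponding operator for $L$. Modulo the maximal ideal of $R_M$, that operator is an automorphism of $i^L_{P\cap L}\sigma$ which fixes a nonzero map from the Whittaker representation. By (B) this representation is irreducible, so the automorphism is the identity.

Thus $\sW^\circ$ acts trivially on $\hat I\otimes_{R_M}k$. By averaging, bases of this quotient lift to invariant bases. So $\hat I^\circ=\hat I^{\sW^\circ}$ is flat over $R^\circ$, and
\[\hat I=\hat I^\circ\otimes_{R^\circ}R_M,\qquad \hat I^\circ\otimes_{R^\circ}k=i_P^G\sigma .\]
This proves i).

\emph{Step 3: $v$ identifies $\hat W$ with $\hat I^{\sW}$.} Since $\pi_0$ has multiplicity one, the composite of $v$ with $\hat I\to i_P^G\sigma\to\pi_0$ is nonzero. Lifting $\hat I\to\pi_0$ to the projective cover $\hat W$ shows that $v$ is split injective. On the other hand $\hat I^{\sW}$ is torsion-free over $R$, and it is irreducible over the fraction field by Galois descent. So it is indecomposable, and equals the image of $v$.

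\emph{Step 4: the spectral action.} View $k[\Omega]\otimes\cO$ as the algebra of $\cO$-valued functions on $\Omega$. Its ring of global sections is $R^\circ$, with $r$ corresponding to $(\omega r)_{\omega\in\Omega}$. Proposition \ref{prop:filtration} for $A=\Gamma_\fm\hat\sigma$ gives
\[k[\Omega]*\Gamma_\fm\hat I\cong\Gamma_\fm(\hat I^{\oplus\Omega}),\]
with $r\in R^\circ$ acting by $(\omega r)_\omega$. By Step 3, $k[\Omega]*\cW=\Gamma_\fm X$ for an $R^\circ$-stable direct summand $X\subset\hat I^{\oplus\Omega}$.

The map $\cO\to k[\Omega]\otimes\cO$ given by $r$ induces the map $(\omega r\cdot v)_\omega:\hat W\to X$. Let $r$ run through a basis of $\mathrm{Frac}\,R^\circ$ over $\mathrm{Frac}\,R$. The resulting map $\cO^{|\Omega|}\to k[\Omega]\otimes\cO$ has an inverse up to a nonzero element of $R$. Hence, over $\mathrm{Frac}\,R$, the summand $X$ agrees with the image of the split injection
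\[\hat I^\circ\to\hat I^{\oplus\Omega},\qquad y\mapsto(A_\omega y)_\omega.\]
Two direct summands of a torsion-free module with the same generic fibre are equal. So $X\cong\hat I^\circ$ over $R^\circ$.

The sheaf $k[\Omega]\otimes\cO_\cN$ is obtained from $k[\Omega]\otimes\cO$ by taking successive cones of a regular system of parameters of $R^\circ$. Therefore
\[k[\Omega]*a(\cO_\cN)\cong\hat I^\circ\otimes_{R^\circ}k=i_P^G\sigma.\]
Passing to the summand given by the trivial representation of $\Omega$, we find that $a(\cO_\cN)$ is a nonzero subrepresentation of $i_P^G\sigma$ and a quotient of $\hat W$. Since $\Hom(\hat W,i_P^G\sigma)$ is a line and $\pi_0\subset i_P^G\sigma$, it is $\pi_0$.
\end{proof}

\subsection{Crossing a wall}

Suppose first that $G$ has rank one over $M$ and that $\lambda_\tau\notin C(P)$. By \eqref{eq:eis} we have $E_P(\tau,\Lambda)=i_{b\sharp}\Pi$ and $E_{\overline P}(\tau,\Lambda)=i_{b!}\Pi$, for the same non-basic $b$ and the same $\Pi$. Let $Z(\tau,\Lambda)$ be the fibre of the canonical map $i_{b\sharp}\Pi\to i_{b!}\Pi$. It is the part of $E_P(\tau,\Lambda)$ on the strata other than $b$, all of which have norm $<|\lambda_\tau|$.

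\begin{prop}\label{prop:wall}
In this situation the following hold, where $\beta$ denotes the positive root if there is one.
\begin{enumerate}
\item[i)] If $S^\circ=T$, then $Z(\tau,\Lambda)=0$.
\item[ii)] If $\langle\lambda_\tau,\beta^\vee\rangle=-1$, then $Z(\tau,\Lambda)=0$.
\item[iii)] If $\langle\lambda_\tau,\beta^\vee\rangle=-2$, there is an exact triangle, with all maps commuting with $R_M$,
\[Z(\tau,\Lambda)\to E_P(\tau\otimes\beta,\Lambda)\xrightarrow{h_\beta}E_P(\tau\otimes\beta,\Lambda).\]
\end{enumerate}
\end{prop}

\begin{proof}
In i) and ii) it suffices to prove the vanishing for $\Lambda=k$.

i) If $S=S_M$, Propositions \ref{prop:filtration} and \ref{prop:trivial} give
\[E_P(\tau)\cong\tau*E_P(1)\cong\tau*E_{\overline P}(1)\cong E_{\overline P}(\tau),\]
which is supported at $b$.

Otherwise let $V=\mathrm{Ind}_{S_M}^S\tau$. Then $V|_{S_M}=\tau\oplus\tau'$ with $\lambda_{\tau'}\in C(P)$, and $V\otimes k[\Omega]\cong V\oplus V$. Put $X=V*\pi_0$. The filtration of $V*E_P(1)$ is a triangle
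\[i_{b\sharp}\sigma_\tau\to X\oplus X\to i_{b'!}\sigma_{\tau'}.\]
The stalk of $X\oplus X$ at $b$ cannot be irreducible, so $b'=b$ and $i_b^*X\cong\sigma_\tau$. Hence $\Hom(i_{b\sharp}\sigma_\tau,X)$ is a line. After a change of basis the first map is $(u,0)$, with $u$ an isomorphism at $b$. The cone of $u$ is a summand of $i_{b!}\sigma_{\tau'}$ with zero stalk at $b$, so it vanishes. Thus $i_{b\sharp}\sigma_\tau\cong X\cong i_{b!}\sigma_{\tau'}$.

\medskip
In the remaining cases $\Omega=1$ and $\Lambda_G=k[h]/h^2$ with $h=h_\beta$, and $E_P(1,\Lambda_G)\cong\pi_0\otimes\Lambda_G$. Let $x$ be the component in $\fs_{\mathrm{der}}\cong\mathfrak{sl}_2$ of the tautological element of $\fs$. For $V\in\Rep(S)$, let $y$ be the endomorphism of $V\otimes\cO$ given by the action of $x$. On the $\nu$-weight space over $\ft$, it is multiplication by $\frac12\langle\nu,\beta^\vee\rangle h$.

ii) Let $V=\tilde\tau$, so that $V|_{S_M}=\tau\oplus(\tau\otimes\beta)$. The top graded piece of $V*E_P(1,\Lambda)$ is supported at one point $b'$. Let $N$ be the total cohomology of the stalk of $V*\pi_0$ at some other point. Then $N\otimes\Lambda_G$ is the cohomology of the stalk of $E_P(\tau,\Lambda_G)$ there. By Proposition \ref{prop:filtration}, $y\otimes1$ acts on it as $-\frac12\otimes h$. Applying both to $n\otimes1$ gives $yn\otimes1=-\frac12n\otimes h$, so $N=0$. The filtration for $\Lambda=k$ now shows that $E_P(\tau)$ is supported at $b'$, which must be $b$.

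iii) The representation $\tau_0=\tau\otimes\beta$ extends to $S$. Let $V=\tau_0\otimes\fs_{\mathrm{der}}$, so that $V|_{S_M}=\tau\oplus\tau_0\oplus(\tau_0\otimes\beta)$. Multiplying by $x$ and pairing with $x$ give maps
\[\iota:\tau_0\otimes\cO\to V\otimes\cO,\qquad \kappa:V\otimes\cO\to\tau_0\otimes\cO.\]
We scale them so that over $\ft$ both are multiplication by $h$ on $\tau_0$. Again the top graded piece is supported at one point $b'$. Fix another point, and let $N$ and $N_0$ be the total cohomology of the stalks of $V*\pi_0$ and $\tau_0*\pi_0$ there. For $\Lambda=\Lambda_G$, projection to the middle graded piece gives a $\Lambda_G$-linear map
\[g=g_0+g_1h:N\otimes\Lambda_G\to N_0\otimes\Lambda_G,\]
whose kernel is the image of the cohomology of the bottom piece. Proposition \ref{prop:filtration} gives
\[gy=0,\qquad (y+h)|_{\ker g}=0,\qquad g\iota=h,\qquad\kappa=hg.\]
The maps $y,\iota,\kappa$ are extended from $k$-linear maps between $N$ and $N_0$, so we may compare coefficients of $h$.

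The first two relations give $y^2+hy=0$. Hence $y=0$, and $h$ kills $\ker g$. The last relation gives $g_0=0$, and then the third gives $g_1\iota=1$. Now $\ker g$ contains $\ker g_1\otimes\Lambda_G$ and is killed by $h$, so $\ker g_1=0$. Thus $\iota:N_0\to N$ is bijective.

The sheaf $\tau_0*\pi_0=E_P(\tau_0)$ lives on a basic stratum. If $b\ne b'$, we could take our point to be $b$ and would get $i_b^*E_P(\tau)=0$. So $b=b'$. By d\'evissage, $\iota:E_P(\tau_0,\Lambda)\to V*E_P(1,\Lambda)$ is an isomorphism away from $b$ for every $\Lambda$. Restricting the filtration to the strata other than $b$ gives the triangle.
\end{proof}

We return to general $G$.

\begin{cor}\label{cor:gallery}
For any $\tau\in\Irr(S_M)$ and any $P$, there are a parabolic $P'$ with $\lambda_\tau\in C(P')$ and a map $E_P(\tau,\Lambda)\to E_{P'}(\tau,\Lambda)$ with the following properties.
\begin{enumerate}
\item[i)] Its fibre is supported on $\{|b|<|\lambda_\tau|\}$.
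\item[ii)] It is an isomorphism if $\langle\lambda_\tau,\gamma^\vee\rangle\ge-1$ for all positive roots $\gamma$.
\item[iii)] Suppose that $\lambda_\tau=\lambda-\beta$, where $\lambda\in C(P)$ and $\beta$ is a positive root with $\langle\lambda,\beta^\vee\rangle=0$. Suppose also that $|\langle\beta,\gamma^\vee\rangle|\le1$ for all roots $\gamma\ne\pm\beta$. Then its fibre is the fibre of $h_\beta$ acting on an object of $\cC^0$. In particular $E_P(\tau,\Lambda)\in\cC$, its stalks lie in degrees $0$ and $1$, and their $H^1$ is killed by $h_\beta$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $C(P')$ be the chamber containing $\lambda_\tau$ which is nearest to $C(P)$, and choose a minimal gallery $P=P_0,\dots,P_m=P'$. The point $\lambda_\tau$ lies strictly beyond each wall that is crossed. Two consecutive parabolics lie in a parabolic $Q$ whose Levi $L$ has rank one over $M$. By transitivity we get triangles
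\[\Eis_QZ_L(\tau,\Lambda)\to E_{P_{i-1}}(\tau,\Lambda)\to E_{P_i}(\tau,\Lambda).\]
This gives i), and ii) follows from Proposition \ref{prop:wall}.

In iii), only the wall of $\beta$ contributes, say at step $i$. Its contribution is the fibre of $h_\beta$ on $E_{P_{i-1}}(\tau\otimes\beta,\Lambda)$, and $\lambda_{\tau\otimes\beta}=\lambda$. Let $\gamma$ be a positive root whose wall was crossed earlier. Then $\langle\lambda-\beta,\gamma^\vee\rangle<0\le\langle\lambda,\gamma^\vee\rangle$, which forces $\langle\lambda,\gamma^\vee\rangle=0$. So $\lambda$ is dominant for the roots that are positive for $P_{i-1}$. By ii), $E_{P_{i-1}}(\tau\otimes\beta,\Lambda)\in\cC^0$.
\end{proof}

\subsection{Exactness on stalks}

Call $V\in\Rep(S)$ \emph{small} if $|\langle\nu,\gamma^\vee\rangle|\le1$ for all weights $\nu$ of $V$ and all roots $\gamma\ne\pm\nu$. The inductions to $S$ of the minuscule representations of $S^\circ$ (including characters) are small. So are the inductions of the $L(\theta)$, for $\theta$ the short dominant root of a simple factor. These form a faithful family stable under duality. Hence every irreducible representation of $S$ is a summand of a tensor product of small ones.

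\begin{prop}\label{prop:exact}
\begin{enumerate}
\item[i)] $V*\cC^0\subset\cC^0$ for every $V\in\Rep(S)$.
\item[ii)] If $V$ is a tensor product of small representations, then $\dim\Hom(\cW,V*E_P(1))=\dim V^{S_M}$.
\end{enumerate}
\end{prop}

\begin{proof}
i) We may assume that $V$ is small. By \eqref{eq:eis} and Lemma \ref{lem:devissage}, it suffices to show that $V*E_P(\tau)\in\cC^0$ whenever $\lambda=\lambda_\tau\in C(P)$. Let $L$ be the centralizer of $\lambda$ in $G$. The roots of $S_L^\circ$ are the roots orthogonal to $\lambda$. Let $\mathfrak d$ be the product of the $h_\beta$ over the positive ones.

The graded pieces of $V*E_P(\tau,\Lambda)$ are sums of objects $E_P(\tau',\Lambda)$ with $\lambda_{\tau'}=\lambda+\nu$, for weights $\nu$ of $V$. If $-\nu$ is a positive root of $S_L^\circ$, then Corollary \ref{cor:gallery} iii) applies. Otherwise Corollary \ref{cor:gallery} ii) applies. Each weight occurs in only one graded piece. Hence $V*E_P(\tau,\Lambda)$ lies in $\cC$, its stalks lie in degrees $0$ and $1$, and their $H^1$ is killed by $\mathfrak d$.

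Now take $\Lambda=\Lambda_L$. Extend $\tau$ to $S_L^\circ S_M$ and induce to $S_L$. All weights of the resulting representation $V'$ equal $\lambda$. Propositions \ref{prop:filtration} and \ref{prop:trivial} for $L$ give $\Lambda_L$-linear isomorphisms
\[E_{P\cap L}(V'|_{S_M},\Lambda_L)\cong V'*E_{P\cap L}(1,\Lambda_L)\cong\bigl(V'*E_{P\cap L}(1)\bigr)\otimes_k\Lambda_L .\]
Apply $\Eis_{PL}$ and then $V*$. We find that $V*E_P(\tau,\Lambda_L)$ is a $\Lambda_L$-linear summand of an object of the form $X\otimes_k\Lambda_L$. So the cohomology of its stalks is free over the local ring $\Lambda_L$. Since $\mathfrak d\ne0$ in $\Lambda_L$, the $H^1$ of each stalk vanishes. The $H^1$ for $\Lambda=k$ is a quotient of it, because $H^2$ vanishes for all $\Lambda$.

ii) Let $\chi(A)$ be the Euler characteristic of $\RHom(\cW,A)$. We show that
\[\chi(V*E_P(\tau))=\dim(V\otimes\tau)^{S_M}\]
for all $\tau$ and $P$ with $\lambda_\tau\in C(P)$, by induction on the number of tensor factors of $V$.

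Let $V=1$. The sheaf $E_P(\tau)$ lives on the trivial stratum only if $b_\tau=1$, since $H^1(F,M)\to H^1(F,G)$ is injective. So the formula follows from (A). Next let $V'$ be small. By Corollary \ref{cor:gallery}, the class of $V'*E_P(\tau)$ in $K_0(\cC)$ is a sum of classes $[E_{P'}(\tau')]$ with $\lambda_{\tau'}\in C(P')$, one for each irreducible summand $\tau'$ of $V'\otimes\tau$. This gives the inductive step. By i) and \eqref{eq:whit}, the Euler characteristic is a dimension.
\end{proof}

By Lemma \ref{lem:cone} ii) and Proposition \ref{prop:trivial}, it follows that $a(\cD)\subset\cC$.

\subsection{Full faithfulness}

\begin{prop}\label{prop:ff}
For $\mathcal G\in\Perf(\fX)$ and $\cF\in\cD$, the map $\RHom(\mathcal G,\cF)\to\RHom(a\mathcal G,a\cF)$ is an isomorphism. Moreover $c_\psi(a\cF)\cong\cF$, naturally in $\cF$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:cone} ii) and duality, we may take $\mathcal G=\cO$ and $\cF=V\otimes\cO_\cN$. By Proposition \ref{prop:exact} both sides then lie in degree zero. We must show that
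\[u_V:(V\otimes\cO(\cN))^S\to\Hom(\cW,V*\pi_0)\]
is bijective. It suffices to treat $V=V'\otimes k[\Omega]$, with $V'$ a tensor product of small representations. The target then has dimension $\dim V'^{S_M}$. So does the source, by Kostant's multiplicity formula \cite{Kos} and the equality $S_M=T\cdot Z_S(S^\circ)$. It remains to prove that all the $u_V$ are injective.

An element of the source lifts to a map $f:\cO\to V\otimes\cO$. Under \eqref{eq:whit}, its image is the composite of a surjection $W_\psi\to\pi_0$ with $f*\pi_0$. So it lies in $\ker u_V$ exactly when $f*\pi_0=0$. This condition is stable under tensoring and composing with other maps. Hence there is an $S$-stable ideal $J\subset\cO(\cN)$ with $\ker u_V=(V\otimes J)^S$ for all $V$.

Let $p_1,\dots,p_r$ be homogeneous generators of $\cO(\fs)^{S^\circ}$ spanning an $\Omega$-stable subspace. Consider
\[f=dp_1\wedge\dots\wedge dp_r:\cO\to V\otimes\cO,\]
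where $V$ is $\bigwedge^r\fs^*$ twisted by a character of $\Omega$. By \cite{Kos}, $f$ vanishes at all non-regular elements. Its restriction to $\ft$ is the Jacobian, namely $\prod_{\beta>0}h_\beta$ times a nonzero vector of weight zero.

We claim that $f*\pi_0\ne0$. The trivial $G$-bundle has no $P$-reduction of positive degree. So the graded pieces of $V*E_P(1,\Lambda_G)$ with $n>0$ vanish on the trivial stratum, and there is a projection to $\gr_0$ on that stratum. The composite of $f*E_P(1,\Lambda_G)$ with this projection is multiplication by $f|_\ft$. It is nonzero, because $\prod h_\beta\ne0$ in $\Lambda_G$. Since $E_P(1,\Lambda_G)$ is a sum of copies of $k[\Omega]*\pi_0$, the claim follows.

As $\pi_0$ is irreducible, $f*\pi_0$ is injective on stalks, so its cone lies in $\cC^0$. By Proposition \ref{prop:exact}, every map $V^{\otimes j}*\pi_0\to V^{\otimes j+1}*\pi_0$ induced by $f$ is then injective on stalks. Hence $f^{\otimes n}*\pi_0\ne0$ for all $n$.

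Suppose that $J\ne0$. Its zero set is a proper closed invariant subset of the integral variety $\cN$, so it misses the regular orbit. Then $f$ vanishes on it, and $f^{\otimes n}\in V^{\otimes n}\otimes J$ for large $n$. This is a contradiction, so $J=0$.

Finally, the projection $a_\psi\cF\to a\cF$ gives a map $\cF\to c_\psi(a\cF)$. By \eqref{eq:whit} and what we have just proved, it induces an isomorphism on $\RHom$ from each bundle on $\Par_G$ attached to a representation of $\hat G$. So it is an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\cC_{<s}\subset\cC$ consist of the objects supported on $\{|b|<s\}$. For $A\in\cC$ and $\rho\in\Irr(S)$, put
\[m_\rho(A)=\RHom(\rho*\cW,A)=\RHom\bigl(W_\psi,i_1^*(\rho^\vee*A)\bigr).\]
This lies in degree zero if $A\in\cC^0$. For $\cF\in\cD$, Proposition \ref{prop:ff} gives $m_\rho(a\cF)=\Hom_S(\rho,\cF)$.

\medskip\noindent\textbf{Step 1: top stalks.}
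By Corollary \ref{cor:gallery} i), any $E_P(\tau)$ is supported on $\{|b|\le|\lambda_\tau|\}$, and its stalks of norm $|\lambda_\tau|$ lie in degree zero. In particular the summand $\rho*\pi_0$ of $\rho*E_P(1)$ is supported on $\{|b|\le|\rho|\}$. We claim:
\begin{quote}
$(\dagger)$ Let $(b,\pi)\in\Pi_\phi^{\Eis}$ have cuspidal support $\sigma_\tau$. There is a $\rho$ containing $\tilde\tau$, so with $|\rho|=|b|$, such that $\pi$ is a quotient of $i_b^*(\rho*\pi_0)$ and $m_\rho(i_{b!}\pi)\ne0$.
\end{quote}
Choose $P$ with $\lambda_\tau\in C(P)$ such that $\pi$ is a quotient of $i_{P_b}^{G_b}\sigma_\tau$. Let $V=\mathrm{Ind}_{S^\circ S_M}^S\tilde\tau$. Its weights lie in the convex hull of the absolute Weyl orbit of $\lambda_\tau$. On this set the dominant weight $\xi_P$ attains its maximum at $\lambda_\tau$. So $E_P(\tau)$ is a summand of the top graded piece of $V*E_P(1)$. The stalks at $b$ of all graded pieces lie in degree zero. Hence the composite
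\[(V\otimes k[\Omega])*\pi_0=V*E_P(1)\to E_P(\tau)\to i_{b!}\pi\]
is surjective at $b$. It is nonzero at $b$ on some summand $\rho*\pi_0$, and adjunction gives $m_\rho(i_{b!}\pi)\ne0$.

\medskip\noindent\textbf{Step 2: the sheaves $i_{b!}\pi$.}
We argue by induction on $s$, which ranges over the discrete set of norms of elements of $X^*(T)$. We show that the $a\Nb_\rho$ with $|\rho|=s$ are exactly the $i_{b!}\pi$ with $(b,\pi)\in\Pi^{\Eis}_\phi$ and $|b|=s$. The induction hypothesis and Lemma \ref{lem:cone} iii) give $\cC_{<s}=a(\cD_{<s})$. This has the following consequence.
\begin{quote}
$(*)$ If $\cF\in\cD$ has no type of norm $<s$, then $a\cF$ vanishes on $\{|b|<s\}$.
\end{quote}
Indeed, the Koszul resolution of $\cO_\cN$ involves only representations of $\Omega$, so $\cF$ is right orthogonal to $\cD_{<s}$. If $j$ is the inclusion of $\{|b|<s\}$, the map $j_!j^*a\cF\to a\cF$ therefore vanishes.

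Let $|\rho|=s$. By Lemma \ref{lem:cone}, Step 1 and $(*)$, the object $a\Nb_\rho$ is supported on $\{|b|=s\}$. So it is a direct sum of objects $i_{b!}\Pi_b$. The functors $m_{\rho'}\circ i_{b!}$ are t-exact. By $(\dagger)$, each constituent of $H^n(\Pi_b)$ thus contributes a type of norm $s$ to $H^n(\Nb_\rho)$. But $\Nb_\rho$ has exactly one such type, namely $\rho$, with multiplicity one and in degree zero. Hence $a\Nb_\rho\cong i_{b_\rho!}\pi_\rho$ with $\pi_\rho$ irreducible. We also see that $\rho$ is the representation which $(\dagger)$ attaches to this pair.

Conversely, by $(\dagger)$ every pair of norm $s$ is a constituent of an object of $a(\cD_{\le s})$. By Lemma \ref{lem:cone} iii) it is one of the $(b_\rho,\pi_\rho)$. This completes the induction.

So $a:\cD\to\cC$ is an equivalence with inverse $c_\psi$, the map $\rho\mapsto(b_\rho,\pi_\rho)$ is a bijection, and the first formula holds. The decomposition of $i_P^G\sigma$ follows from Proposition \ref{prop:trivial} and Lemma \ref{lem:cone} i).

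\medskip\noindent\textbf{Step 3: the sheaves $i_{b\sharp}\pi$.}
We first show that every $E_P(\tau)$ lies in $\cC$. Suppose that $G$ has rank one over $M$ and that there is a positive root $\beta$. Then $\fs_{\mathrm{der}}*E_P(\tau\otimes\beta)$ has graded pieces $E_P(\tau)$, $E_P(\tau\otimes\beta)$ and $E_P(\tau\otimes\beta^2)$. The claim follows by descending induction on $\langle\lambda_\tau,\beta^\vee\rangle$.

In this case every $i_{b!}\pi$ in $\cC$ has the form $E_{P'}(\tau')$ with $|\lambda_{\tau'}|=|b|$. For non-basic $b$ this is \eqref{eq:eis}. For basic $b$ it holds because $E_{P'}(\tau')=a(\tilde\tau'\otimes\cO_\cN)$ is irreducible by Step 2. So $Z(\tau,k)$ is built from objects $E_{P'}(\tau')$ with $|\lambda_{\tau'}|<|\lambda_\tau|$. For general $G$, the triangles in the proof of Corollary \ref{cor:gallery} now give $E_P(\tau)\in\cC$ by induction on $|\lambda_\tau|$.

Apply Lemma \ref{lem:devissage} to the part of a stalk of $i_{b\sharp}(-)$ whose cuspidal supports are not among the $\sigma_\tau$. With \eqref{eq:eis}, this shows that $i_{b\sharp}\pi\in\cC$ for all $(b,\pi)\in\Pi_\phi^{\Eis}$.

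Let $(b,\pi)=(b_\rho,\pi_\rho)$ and $s=|\rho|$. By Lemma \ref{lem:cone} iv), the map $a\Db_\rho\to i_{b!}\pi$ has cone in $\cC_{<s}$. Adjunction gives a map $i_{b\sharp}\pi\to a\Db_\rho$ whose cone also lies in $\cC_{<s}$. Its source and target are left orthogonal to $\cC_{<s}$, so the cone is zero. This is the second formula.

\medskip\noindent\textbf{Step 4: the hadal t-structure.}
By the first two formulas, $a$ takes the generators of each half of the perverse-coherent t-structure into the corresponding half of the hadal t-structure. So $a$ is t-exact, and it preserves images in the heart. It takes $\Db_\rho\to\Nb_\rho$ to a nonzero multiple of the canonical map $i_{b\sharp}\pi\to i_{b!}\pi$. Hence $a(IC_\rho)\cong i_{b\sharp!}\pi$.

\medskip\noindent\textbf{Step 5: $\cC$ is a direct factor.}
Finite sheaves with different parameters are orthogonal, so there is nothing to prove if $\Pi^{\Eis}_\phi=\Pi_\phi(G)$. In general, let $\cC'$ consist of the finite objects of $D(\Bun_G)_\phi$ with no constituent in $\Pi_\phi^{\Eis}$. Since $\cC$ is generated by its objects $i_{b\sharp}\pi$, the category $\cC'$ is the right orthogonal of $\cC$ among these finite objects. So it is stable under all the functors $V*$. We must show that $\RHom(A,\cC)=0$ for $A\in\cC'$.

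Let $H$ be the union of the absolute Weyl translates of the $\fa_L$ with $L\supsetneq M$. By Section \ref{sec:statement}, objects of $\cC'$ are supported on strata whose slope lies in $H$. Choose $\lambda\in X_*(A_M)$ outside $H$. Let $V^{(n)}$ be the irreducible $\hat G$-module with extremal weight $n\lambda$, and let $\rho_n$ be an irreducible $S$-summand having the weight $n\lambda$.

The slopes in the support of $T_{V^{(n)}}A$ lie within a bounded distance of the convex hull of the Weyl orbit of $n\lambda$. The only points of this convex hull with norm $n|\lambda|$ are its vertices, and they lie outside the closed cone $H$. So for large $n$, the object $\rho_n*A$ is supported on $\{|b|<n|\lambda|\}$. By $(*)$, $a\delta_{\rho_n}$ vanishes on this open set. Hence
\[0=\RHom(\rho_n*A,a\delta_{\rho_n})=\RHom(A,a\delta_{\rho_n^\vee\otimes\rho_n}).\]
It follows that $\RHom(A,a\delta_1)=0$. By the stability of $\cC'$, the same holds for every $\delta_\rho$.

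Let $I\subset\cO_\cN$ be the ideal of the origin. Each type has finite multiplicity in the graded ring $\cO(\cN)$. So by $(*)$, for large $n$ the object $a(I^n)$ vanishes on an open set containing the support of $A$. The quotient $\cO_\cN/I^n$ is an iterated extension of sheaves $\delta_\rho$. Hence $\RHom(A,\pi_0)=0$. By stability and Lemma \ref{lem:cone} ii), $\RHom(A,\cC)=0$.

\medskip\noindent\textbf{Step 6: the perverse t-structure.}
Let $\cF\in\cD$ be a sheaf. By Lemma \ref{lem:cone} ii) and Proposition \ref{prop:exact}, the stalks of $a\cF$ lie in degrees $\le0$. Suppose that the finite complex $i_{b'}^!a\cF$ has its lowest cohomology in degree $n$, and let $\pi'$ be an irreducible subrepresentation of it. Then $\Hom(i_{b'!}\pi',a\cF[n])\ne0$. By Step 5 we have $i_{b'!}\pi'=a\Nb_{\rho'}$ for some $\rho'$, so
\begin{equation}\label{eq:ext}
\mathrm{Ext}^n(\Nb_{\rho'},\cF)\ne0,\qquad|\rho'|=|b'| .
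\end{equation}
Thus $n\ge0$, and $a\cF$ is perverse. This proves iii).

Finally let $(b,\pi)=(b_\rho,\pi_\rho)$. The map $i_{b!}\pi=a\Nb_\rho\to a\delta_\rho$ is a surjection of perverse sheaves. By Lemma \ref{lem:cone} i) and $(*)$, it is an isomorphism on $\{|b'|\le|b|\}$. If $|\rho'|>|\rho|$, then $\rho$ is not a type of $\Nb_{\rho'}$, so $\Hom(\Nb_{\rho'},\delta_\rho)=0$. By \eqref{eq:ext}, $H^0(i_{b'}^!a\delta_\rho)=0$ for $|b'|>|b|$. So $a\delta_\rho$ has no subobject supported on the boundary of the stratum $b$, and $a\delta_\rho\cong i_{b!*}\pi$. \qed

\section{Applications}

\subsection{Groups with a classical correspondence}\label{sec:classical}

We now make the classical hypotheses precise. They are imposed on every Levi subgroup $L$ of $G$, including $G$. The first is contained in the assumptions of \cite[Theorem 3.3.2]{Cas}.
\begin{itemize}
\item[(H1)] The irreducible representations of the groups $L_b(F)$, for $b$ basic, are partitioned into packets indexed by Weil--Deligne parameters $\phi'$. The packet of $\phi'$ is in bijection with $\Irr\bigl(S_{\phi'}/(S_{\phi'}\cap\hat L_{\mathrm{der}})^\circ\bigr)$, compatibly with the Kottwitz map \cite[Conjecture F]{Kal}. A representation is essentially square-integrable if and only if its parameter is discrete. A packet consists of supercuspidals if and only if its parameter is discrete with trivial monodromy. The Fargues--Scholze parameter is the semisimplification of the classical one.
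\item[(H1$^+$)] In addition, the packet of each supercuspidal parameter contains exactly one $\psi$-generic representation of $L(F)$, labelled by the trivial representation. The endoscopic character identities hold in the form assumed in \cite{HKW}.
\end{itemize}
We use the character identities only through the case $b=1$ of \cite[Theorem 1.0.2]{HKW}. It says that for the $\psi$-generic member $\sigma$ of the packet of the supercuspidal parameter $\phi$ of $M$,
\begin{equation}\label{eq:HKW}
\sum_i(-1)^i\bigl[H^i(i_1^*T_V\sigma):\sigma\bigr]=\dim V^{S_M}\qquad(V\in\Rep(\hat M)).
\end{equation}

\begin{thm}\label{thm:classical}
Let $\phi$ be generic. Assume either \textup{(H1$^+$)}, or \textup{(H1)} together with \cite[Conjecture 3.1.3]{Cas} for the parameter $\phi$ of $M$. Then \textup{(A)} and \textup{(B)} hold, and $\Pi_\phi^{\Eis}=\Pi_\phi(G)$.
\end{thm}

\begin{proof}
By genericity, a representation of $L_b(F)$ with $b$ basic and Fargues--Scholze parameter $\phi$ has classical parameter $\phi$. If $L\supsetneq M$ this is not discrete, so the representation is not essentially square-integrable. In particular $\Pi_\phi^{\Eis}=\Pi_\phi(G)$. Also $\Pi_\phi(M)$ is the classical packet.

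\emph{Condition \textup{(A)}.} Assume (H1$^+$). By Theorem \ref{thm:middle}, each $\tau*\sigma$ is a direct sum of irreducible representations in degree zero. Let $m(\tau)\ge0$ be the multiplicity of $\sigma$ in it. By \eqref{eq:HKW}, $\sum_\tau[V:\tau]\,m(\tau)=[V:1]$ for all $V\in\Rep(\hat M)$. Every $\tau$ occurs in some $V$, and $m(1)=1$. So $m(\tau)=0$ for $\tau\ne1$. By adjunction,
\[\dim\Hom(\tau*\sigma,\tau'*\sigma)=\dim\Hom_{S_M}(\tau,\tau').\]
Hence the $\tau*\sigma$ are irreducible and distinct. On each basic stratum their number equals the finite size of the packet, so they exhaust it.

Under the second assumption, the functor $c_\psi$ for $M$ maps $\Pi_\phi(M)$ bijectively to the set of sheaves $\delta_\tau$. The member $\sigma$ corresponding to $\tau=1$ is then the only $\psi$-generic one. By Lemma \ref{lem:semisimple}, $\tau*\sigma$ is a sum of shifts of members of $\Pi_\phi(M)$. By linearity its image under $c_\psi$ is $\delta_\tau$. This gives (A).

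\emph{Condition \textup{(B)}.} Let $L$ have rank one over $M$. For real $t$, let $\phi_t$ be the twist of $\phi$ which corresponds to $\delta_P^t$. We apply Theorem \ref{thm:HC} in three cases.

Suppose that $S_L=S_M$. Then $\sigma$ is not self-conjugate, and $i_P^L\sigma$ has no essentially square-integrable constituent. So it is irreducible.

Suppose that $S_L^\circ=T$ and $[S_L:S_M]=2$. If $i_P^L\sigma$ were irreducible, some $\sigma\otimes\delta_P^t$ would be a pole of $\mu$. So $\phi_t$ would be the semisimplification of a discrete parameter of $L$, with monodromy $N\ne0$. A nonzero $\xi_P$-weight component $N'$ of $N$ is fixed by inertia, and $\phi(\mathrm{Fr})$ scales it by a positive real number. Now some power of $\phi(\mathrm{Fr})$ lies in $T$ and is centralized by $S_L$, so a further power is central in $\hat L$. The scalar is therefore a root of unity, hence $1$. Since $\phi_t(\mathrm{Fr})$ does not fix $N'$, its weight is nonzero. So $N'\in\fs_L\smallsetminus\ft$, a contradiction.

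Suppose that $S_L^\circ$ has a root. The associated map $\mathrm{SL}_2\to S_L$ extends $\phi$ to a discrete parameter of $L$ with nontrivial monodromy and semisimplification $\phi_t$ for some $t$. By (H1), its packet contains an essentially square-integrable representation of some $L_b(F)$ which is not supercuspidal. By (A), its cuspidal support is $\sigma_\tau\otimes\delta_P^t$ for some $\tau$, and $\lambda_\tau\in\fa_L$ because $b$ is basic. This is a pole of $\mu$, so it equals $\sigma_0\otimes\delta_P^{t'}$ with $\mu(\sigma_0)=0$. The central characters of $\sigma_0$ and $\sigma_\tau$ on $A_M(F)$ are both invariant under the reflection, the second because $\phi$ is. So $t=t'$ and $\mu(\sigma_\tau)=0$.

It follows that $\tilde\tau*i_P^L\sigma\cong i_{b!}i_{P_b}^{L_b}\sigma_\tau$ is irreducible; the isomorphism is Proposition \ref{prop:filtration}. The functor $\tilde\tau*$ kills no nonzero object. So $i_P^L\sigma$ is indecomposable, and hence irreducible since $\sigma$ is self-conjugate.
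\end{proof}

\begin{cor}\label{cor:groups}
The conclusions of Theorem \ref{thm:intro} hold for the quasi-split groups $\mathrm{GL}_n$, $\mathrm U_n$, $\mathrm{SO}_{2n+1}$ and $\mathrm{GSp}_4$ over any $p$-adic field.
\end{cor}

\begin{proof}
Their Levi subgroups are products of groups on this list and Weil restrictions of general linear groups. The classical statements in (H1$^+$) are proved in \cite{HT,DKV} for general linear groups, in \cite{Art,Ish,Mok,KMSW,Moe} for odd orthogonal and unitary groups, and in \cite{GT,CG} for $\mathrm{GSp}_4$. Compatibility with Fargues--Scholze parameters is \cite[IX.6, IX.7.4]{FS}, \cite[Theorem 1.0.3]{HKW} and \cite[Theorem II]{DHKZ}.
\end{proof}

\subsection{Principal series}

\begin{cor}\label{cor:principal}
Let $G$ be any quasi-split group, and let $\phi$ be a generic parameter whose minimal Levi subgroup $M$ is a torus. Then \textup{(A)} and \textup{(B)} hold. So Theorem \ref{thm:main} holds for $\phi$, and $\Pi_\phi^{\Eis}$ consists of the constituents of the principal series with parameter $\phi$ of the groups $G_b(F)$, for $b$ in the image of $B(M)$.
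\end{cor}

\begin{proof}
For a torus, $\Irr(S_M)=B(M)$, Hecke operators translate the components of $\Bun_M$, and parameters are given by class field theory \cite[IX.6.5]{FS}. This gives (A).

Let $L$ have rank one over $M$, and let $r$ be the representation of $W_F$ on the Lie algebra of the unipotent radical of the dual Borel of $L$. By \cite{KS}, as $\phi$ varies through its unramified twists, $\mu$ is a nowhere vanishing multiple of
\[\frac{L(1,r)\,L(1,r^\vee)}{L(0,r)\,L(0,r^\vee)}.\]
The numerator is finite at a generic parameter. So $\mu$ has no pole at $\sigma$. It vanishes there exactly when $r$ has invariants, that is, when $S_L^\circ\ne T$. Now (B) follows from Theorem \ref{thm:HC}.
\end{proof}

\subsection{Exactness of Hecke operators and the BM-O bijection}

The following was conjectured in \cite[Conjecture 2.4.1]{Han} and \cite{HL}. It is deduced in \cite{Cas}, for ULA sheaves, from (H1)--(H4).

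\begin{cor}
Under the hypotheses of Theorem \ref{thm:classical}, and in particular for the groups of Corollary \ref{cor:groups}, every Hecke operator is perverse t-exact on $D(\Bun_G)_\phi$ for generic $\phi$. Moreover all stalks of $T_Vi_{b!}\pi$ lie in degree zero when $(b,\pi)\in\Pi_\phi(G)$.
\end{cor}

\begin{proof}
The last statement is Proposition \ref{prop:exact}. The perverse connective part of $D(\Bun_G)_\phi$ is generated under colimits and extensions by the $i_{b!}\pi$, so $T_V$ is right t-exact. It is left t-exact because it is right adjoint to $T_{V^\vee}$.
\end{proof}

\begin{cor}\label{cor:BMO}
Under the same hypotheses, let $(b',\pi')$ be the pair which \cite{BMO} attaches to $(\phi,\rho^\vee)$. Then $b'=b_\rho$, and $\pi'$ and $\pi_\rho$ lie in the same L-packet of $G_{b_\rho}$. For $\mathrm{GL}_n$ the two bijections coincide.
\end{cor}

\begin{proof}
Let $\sigma_\tau$ be the cuspidal support of $\pi_\rho$, and let $L$ be the centralizer of $\lambda_\tau$. The image $b_L\in B(L)$ of $b_\tau$ is basic. Its Kottwitz invariant is the character by which $Z(\hat L)^{W_F}$ acts on $\tau^\vee$. The element $b_\rho$ is the image of $b_L$, and $\pi_\rho$ lies in the packet of $\phi$ for $L_{b_L}=G_{b_\rho}$.

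By Theorem \ref{thm:main} ii), $\tau^\vee$ occurs in the extremal weight space of $\rho^\vee$ of weight $-\lambda_\tau$. The construction of \cite{BMO} applies the basic correspondence for $L$ to this weight space, viewed as a representation of $S_L$. So it gives the same $b_L$ and a member of the same packet. For $\mathrm{GL}_n$ these packets are singletons.
\end{proof}

\appendix

\section{Hecke Operators at Supercuspidal Parameters}

Here $G$ is any connected reductive group over $F$, and $\phi$ is a supercuspidal parameter. We fix $(b,\pi)\in\Pi_\phi(G)$ and write $\pi$ for $i_{b!}\pi$.

\begin{thm}\label{thm:middle}
For every $V\in\Rep(\hat G)$, the complex $T_V\pi$ is a finite direct sum of irreducible supercuspidal representations on basic strata, all in degree zero.
\end{thm}

Verdier duality replaces $\pi$ by $\pi^\vee$ and reverses degrees. Complex conjugation also replaces $\pi$ by a twist of $\pi^\vee$, and it should preserve degrees. It does not act on $\ell$-adic cohomology, so we pass to a realization of motives whose Betti numbers it visibly preserves. We begin with a lemma which is essentially contained in \cite[X.2]{FS}.

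\begin{lem}\label{lem:semisimple}
The element $b$ is basic and $i_{b!}\pi=i_{b*}\pi$. Each $T_V\pi$ is a finite direct sum of shifts $i_{b'!}\pi'[n]$, with $(b',\pi')\in\Pi_\phi(G)$ and $\pi'$ supercuspidal. The integers $n$ are bounded independently of $V$.
\end{lem}

\begin{proof}
The component of $\Par_G$ through $\phi$ consists of the unramified twists of $\phi$. Let $\mathcal Z$ be its ring of functions. By \cite[IX.7]{FS}, all objects in the corresponding direct factor of $D(\Bun_G)$ are supported on basic strata and have supercuspidal stalks. This factor contains $i_{b*}\pi$, which gives the first claim.

Each Bernstein component in the factor is \'etale over $\mathcal Z$, since both are quotients of the torus of unramified characters by finite subgroups. So the fibre of each block over $\phi$ is semisimple. Let $\Pi$ be the universal unramified twist of $\pi$. It is compact, and $\pi$ is a summand of $\Pi\otimes^L_{\mathcal Z}k$. Therefore $T_V\pi$ is a summand of
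\[(T_V\Pi)\otimes_{\mathcal Z}^Lk\cong\bigoplus_{\tau\in\Irr(S_\phi)}(\delta_\tau*\Pi)^{\oplus[V:\tau]},\]
which is a finite sum of shifts of irreducible objects.

Up to twists by characters of $\hat G$, there are finitely many $\tau$. The Hecke operator of a character is induced by an automorphism of $\Bun_G$ and preserves degrees. This gives the bound.
\end{proof}

Let $\mathbf{DM}$ be the category of Voevodsky motives over $\overline{\mathbb F}_q$ with rational coefficients, and $\mathbf{DM}_k$ its extension of scalars to $k$. A \emph{realization} is a colimit-preserving symmetric monoidal functor $\mathbf{DM}\to D(k)$ which sends $\mathbb Q(1)$ to a line in degree zero. It extends to $\mathbf{DM}_k$. The $\ell$-adic realization $r_\ell$ is an example.

\begin{lem}\label{lem:numerical}
There is a realization $\omega$ such that for every compact $X\in\mathbf{DM}_k$ and every $i$:
\begin{enumerate}
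\item[i)] $\dim H^i(\omega X)$ is unchanged when $X$ is conjugated by an automorphism of the field $k$;
\item[ii)] $\dim H^i(r_\ell X)\le\dim H^i(\omega X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Bondarko's weight complex \cite{Bon} is an exact functor $t$ from compact motives to bounded complexes of Chow motives. It is symmetric monoidal by \cite{Aok}. Over $\overline{\mathbb F}_q$ the K\"unneth projectors are algebraic \cite{KM}. By \cite{Jan}, numerical motives therefore form a graded semisimple category, which is Tannakian after the usual change of signs. It has countably many isomorphism classes, so it has a fibre functor over a countable field, and hence over $k$. Place the part of K\"unneth degree $j$ in cohomological degree $j$. This gives a symmetric monoidal functor from complexes of numerical motives to $D(k)$. Let $\omega$ be its composite with $t$, extended by colimits.

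The dimension of $H^i(\omega X)$ is the sum, over $m+j=i$, of the absolute values of the categorical dimensions of the degree $j$ parts of the numerical motives $H^m(tX)$. These integers are invariant under automorphisms of $k$. This proves i).

For ii), motives modulo $\ell$-adic homological equivalence with coefficients in $k$ have finite-dimensional Hom spaces. After removing contractible summands, the image of $tX$ in this category is a complex $t^\bullet$ whose differentials lie in the radical. They vanish in the semisimple numerical category. So $\dim H^i(\omega X)=\sum_{m+j=i}\dim H^j(r_\ell t^m)$. The weight spectral sequence converges to $H^{m+j}(r_\ell X)$, and its term $E_2^{m,j}$ is a subquotient of $H^j(r_\ell t^m)$.
\end{proof}

We use the following results of Scholze \cite[Theorem 3.1, \S\S4--5, Theorem 6.2]{Sch}. There is a $\mathbf{DM}$-linear category $D_{\mathrm{mot}}(\Bun_G)$, glued from the categories $\mathbf{DM}\otimes D(G_b(F),\mathbb Q)$. Its ULA objects are those whose stalks have compact invariants under all open pro-$p$ subgroups. It carries Hecke operators, and these extend to a spectral action of a stack of parameters defined over Tate motives. Base change along $r_\ell$ recovers $D(\Bun_G)$ with its spectral action.

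For a dominant cocharacter $\mu$, let $T_\mu$ be the Hecke operator whose kernel is the intersection motive of the Schubert variety, with the Weil--Deligne action forgotten. It is defined over $\mathbb Q$. Its kernel is ULA, properly supported, and self-dual up to a Tate twist. So, as in \cite[IX.2.2]{FS}, $T_\mu$ preserves ULA objects and commutes with Verdier duality up to a Tate twist.

Rational Tate motives over $\overline{\mathbb F}_q$ are graded vector spaces, so $\omega$ and $r_\ell$ agree on them. Base change along $\omega$ therefore gives a category $D_\omega(\Bun_G)$, glued from the same categories $D(G_b(F),k)$, with an action of the same $\Perf(\Par_G)$. It defines the same maps to the Bernstein centres, since both come from the motivic ones. Hence Lemma \ref{lem:semisimple} holds in $D_\omega(\Bun_G)$, with the same proof. We write $T_V^\omega$ for the Hecke operators there.

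\begin{proof}[Proof of Theorem \ref{thm:middle}]
Fix $\mu$, a basic $b'$, and an open pro-$p$ subgroup $K\subset G_{b'}(F)$. Consider the compact motive
\[X(\pi)=(i_{b'}^*T_\mu i_{b!}\pi)^K\in\mathbf{DM}_k .\]
Up to a Tate twist, its dual is $(i_{b'}^*T_\mu i_{b*}\pi^\vee)^K$. The functor $i_{b*}$ commutes with base change along $\omega$, as its left adjoint preserves compact objects. In $D_\omega(\Bun_G)$ we have $i_{b*}\pi^\vee=i_{b!}\pi^\vee$. Hence
\[\dim H^{-i}(\omega X(\pi))=\dim H^i(\omega X(\pi^\vee)).\]

Since $T_\mu$ is defined over $\mathbb Q$, the complex conjugate of $X(\pi)$ is $X(\overline\pi)$. A supercuspidal representation is unitary up to twist, so $\overline\pi\cong\pi^\vee\otimes\chi$ for a positive character $\chi$. This character extends to an invertible sheaf on $\Bun_G$, pulled back from the maximal split quotient torus of $G$. Twisting by that sheaf commutes with $T_\mu$. So $X(\overline\pi)\cong X(\pi^\vee)$, and Lemma \ref{lem:numerical} i) gives
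\[\dim H^{-i}(\omega X(\pi))=\dim H^i(\omega X(\pi)).\]
Thus the set of degrees occurring in $T_V^\omega\pi$ is symmetric about zero. This holds for every $V$ and every member of $\Pi_\phi(G)$.

By Lemma \ref{lem:semisimple} there is a largest degree $N\ge0$ occurring in any $T_V^\omega\pi$. Choose $V$ and an irreducible $\pi'$ such that $\pi'[-N]$ is a summand of $T_V^\omega\pi$. Then $T^\omega_{V^\vee}\pi'[-N]$ is a summand of $T^\omega_{V^\vee\otimes V}\pi$. So $T_{V^\vee}^\omega\pi'$ lies in degrees $\le0$, and by symmetry it lies in degree zero. The projection $T_V^\omega\pi\to\pi'[-N]$ is adjoint to a nonzero map $\pi\to T_{V^\vee}^\omega\pi'[-N]$. Representations have no negative extensions, so $N=0$.

By symmetry, all the $T_V^\omega\pi$ lie in degree zero. By Lemma \ref{lem:numerical} ii), so do all the $T_V\pi$. The rest of the statement is Lemma \ref{lem:semisimple}.
\end{proof}

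\end{document}
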